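\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\begin{document}
\title{Exponent pairs for all smooth moduli and a hybrid sub-Weyl bound for Dirichlet $L$-functions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that every exponent pair of van der Corput's method holds for character sums over arbitrary intervals to every smooth modulus, squarefree or not. Combining this with an amplified differencing step, we prove that
$$L(\tfrac12+it,\chi)\ll_\epsilon \bigl(q(1+|t|)\bigr)^{\frac{341}{2128}+O(\delta)+\epsilon},\qquad \tfrac{341}{2128}=0.16024\ldots,$$
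for all real $t$ and all primitive characters $\chi$ to $q^\delta$-smooth moduli $q$.
\end{abstract}

\section{Introduction}

Let $\chi$ be a nonprincipal Dirichlet character modulo $q$, and put
$$S=\sum_{M<n\le M+N}\chi(n).$$
Wherever the interval is placed, one expects that
\begin{equation}\label{conj}
S\ll_\epsilon N^{1/2}q^\epsilon.
\end{equation}
For $M=0$ this is essentially the Lindel\"of hypothesis in the $q$-aspect. For a general modulus the basic estimates for $S$ are those of P\'olya--Vinogradov and of Burgess \cite{burgess}. For the $L$-function, Petrow and Young \cite{py} have proved the Weyl bound
$$L(\tfrac12+it,\chi)\ll_\epsilon \fq^{1/6+\epsilon},\qquad \fq=q(1+|t|).$$

More is known when $q$ is $q^\delta$-smooth, meaning that it has no prime factor above $q^\delta$. Heath-Brown \cite{hb} introduced a $q$-analogue of van der Corput's method, which Graham and Ringrose \cite{gr} iterated. Irving \cite{irving} passed the Weyl exponent. For primitive $\chi$ and squarefree, $q^\delta$-smooth $q$ he obtained
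\begin{equation}\label{irv}
S\ll_\epsilon N^{\frac{23}{41}}q^{\frac{11}{82}+O(\delta)+\epsilon},\qquad L(\tfrac12,\chi)\ll_\epsilon q^{\frac{27}{164}+O(\delta)+\epsilon}.
\end{equation}
Call $(\kappa,\lambda)$ a \emph{van der Corput pair} if it arises from $(0,1)$ by applying the maps
$$A(\kappa,\lambda)=\Bigl(\frac{\kappa}{2\kappa+2},\frac{\kappa+\lambda+1}{2\kappa+2}\Bigr),\qquad B(\kappa,\lambda)=\bigl(\lambda-\tfrac12,\kappa+\tfrac12\bigr)$$
finitely often. Then (\ref{irv}) corresponds to $(\frac{11}{82},\frac{57}{82})$, and Irving predicted an analogue for every such pair. Wu and Xi \cite{wx} developed this theory for squarefree moduli, and reduced the exponent $\frac{27}{164}=0.16463\ldots$ to $0.164511$. For powers of a fixed prime there is a parallel theory due to Mili\'cevi\'c \cite{mil}. Both stop at $0.1645\ldots$, which is Rankin's limit for the two processes. Short sums to more general smooth moduli have been estimated by Chang \cite{chang} and by Cochrane, Granville and Zheng \cite{cgz}, whose concern is the range of cancellation rather than the exponents.

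Our first result gives all the classical exponents with no hypothesis except smoothness.

\begin{thm}\label{charthm}
Let $(\kappa,\lambda)$ be a van der Corput pair. If $q$ is $q^\delta$-smooth and $\chi$ is nonprincipal modulo $q$, then for every $M$ and every $N\ge1$ we have
$$S\ll_{\kappa,\lambda,\epsilon}(q/N)^\kappa N^\lambda q^{O_{\kappa,\lambda}(\delta)+\epsilon}.$$
If $\chi$ is primitive and $N\le q$, the same holds with $\chi(n)e(\alpha n)$ in place of $\chi(n)$, uniformly for real $\alpha$.
\end{thm}

Our second result goes below Rankin's limit, uniformly in $q$ and $t$.

\begin{thm}\label{Lthm}
Let $\chi$ be primitive modulo $q$, let $t$ be real, and suppose that $q$ is $\fq^\delta$-smooth. Then
$$L(\tfrac12+it,\chi)\ll_\epsilon \fq^{\frac{341}{2128}+O(\delta)+\epsilon}.$$
\end{thm}

The difficulty in Theorem \ref{charthm} is that complete sums modulo $p^k$, for $k\ge3$, lose square-root cancellation at degenerate stationary points, and differencing creates such points. When $k=3$ the offending residue classes can be cut out at no cost. When $k\ge4$ we make every shift divisible by $p$. The phase then stays $p$-adically close to a monomial, as in \cite{mil}, and never degenerates. We show that there is always room for these extra factors in the shifts. For $k=1$ we use trace functions, following \cite{irving,wx}.

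For Theorem \ref{Lthm} we amplify the sum before differencing it. Amplification of character sums goes back to Friedlander and Iwaniec \cite{fi}. After Poisson summation the shift $h$ and the dual variable $x$ enter the oscillating factors only through $hx$, as in Atkinson's formula. Each pair of amplifying primes gives a different sum with the same coefficients, so Cauchy's inequality replaces $hx$ by one long smooth variable. This last step is the Hal\'asz--Montgomery argument in Heath-Brown's work on the twelfth moment \cite{hb12}; see also Nunes \cite{nunes} and de Faveri and Pandey \cite{fp}. In those papers the different sums come from different large values, whereas here they all come from one.

Both theorems fall well short of (\ref{conj}), and for $q=1$ Bourgain's exponent $\frac{13}{84}$ \cite{bourgain} is smaller than ours. We use no information about zeros. The zero-free half-plane $\Re s>\frac78$ of \cite{openai} gives, by convexity, only the exponent $\frac3{16}$. A proof of the Riemann hypothesis has recently been announced (see \cite{pintz}), and the corresponding statement for Dirichlet $L$-functions would supersede Theorem \ref{Lthm}. It is not known to imply Theorem \ref{charthm}. For general $M$, the usual argument by rational approximation to $M/q$ leads to $(qN)^{1/4+\epsilon}$, and the pair $(\frac1{14},\frac{11}{14})$ is already stronger than this when $N<q^{5/13}$.

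We write $e(x)=e^{2\pi ix}$, and $e_p(x)=e(\{x\}_p)$ for $x\in\Q_p$. Functions modulo $p^k$ are regarded as functions on $\Z_p$. The value of $\epsilon$ may change from line to line. We shall often use the fact that every van der Corput pair satisfies
\begin{equation}\label{pairs}
0\le\kappa\le\tfrac12\le\lambda\le1,\qquad \kappa+\lambda\ge\tfrac34.
\end{equation}
The last inequality holds because $B$ preserves the sum of the entries, while the entries of $A(\kappa,\lambda)$ have sum $1-(1-\lambda)/(2\kappa+2)$.

\section{The $A$-Process}

We need Heath-Brown's inequality in a form without absolute values.

\begin{lem}\label{vdc}
Let $a(n)$ be supported in an interval of length $O(N)$, and let $g$ have period $Q$, with $|g|\le1$. If $H$ is a positive integer with $QH\le N$, then
$$\Bigl|\sum_n g(n)a(n)\Bigr|^2\ll\frac NH\sum_{|h|<H}\Bigl(1-\frac{|h|}H\Bigr)\sum_n a(n+Qh)\overline{a(n)}.$$
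\end{lem}

\begin{proof}
The sum equals $H^{-1}\sum_n g(n)\sum_{h=1}^Ha(n+Qh)$, in which $O(N)$ values of $n$ occur. Apply Cauchy's inequality.
\end{proof}

We now describe the phases to be differenced. They are an analytic version of the classical ones \cite[Chapter 3]{gk}, defined in the same way at every place. Let $v$ be a prime or $\infty$, and let $\C_v$ be the completion of an algebraic closure of $\Q_v$. For $x_0\in\Q_v^\times$ put
$$D(x_0,\rho)=\{x\in\C_v:|x/x_0-1|_v\le\rho\}.$$
Fix a rational $\sigma>0$. We have $|\binom{\pm\sigma}{i}|_v\le C^i$ with $C$ independent of $v$, so the binomial series defines $(x/x_0)^{\pm\sigma}$ on $D(x_0,\rho)$ when $\rho$ is small. We always take $\rho$ small in terms of $\sigma$, and $\eta>0$ small in terms of $\sigma$ and $\rho$. In this section and the next, implied constants may depend on $\sigma$ and $\rho$ but not on $v$.

A \emph{$(\sigma,\rho,\eta)$-phase at $x_0$ with slope $\xi_0\in\Q_v^\times$} is a power series $\phi$ in $x-x_0$ over $\Q_v$ which converges on $D(x_0,\rho)$ and there satisfies
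$$|\phi'(x)(x/x_0)^\sigma-\xi_0|_v\le\eta|\xi_0|_v.$$
It is also a $(\sigma,\rho/4,\eta)$-phase at each $x_1\in D(x_0,\rho/2)\cap\Q_v$, with slope $\xi_0(x_1/x_0)^{-\sigma}$. In proofs we may rescale so that $x_0=\xi_0=1$. Cauchy's inequalities then give, on $D(1,\rho/2)$,
\begin{equation}\label{cauchy}
\phi''(x)=-\sigma x^{-\sigma-1}+O(\eta),\qquad |\phi^{(i)}(x)/i!|_v\le O(1)^i\quad(i\ge1).
\end{equation}

\begin{lem}\label{phasediff}
Let $\phi$ be as above and let $h\in\Q_v$ satisfy $0<|h/x_0|_v\le\eta$. Then $\phi(x+h)-\phi(x)$ is a $(\sigma+1,\rho/4,O(\eta))$-phase at $x_0$ with slope $-\sigma h\xi_0/x_0$.
\end{lem}

\begin{proof}
After rescaling, (\ref{cauchy}) gives $\phi'(x+h)-\phi'(x)=h(-\sigma x^{-\sigma-1}+O(\eta))$. Moreover $|\sigma|_v\asymp1$ uniformly in $v$.
\end{proof}

\section{The $B$-Process}

For $f$ of period $q$ and $w$ smooth and compactly supported, put
$$\hat f(x)=q^{-1/2}\sum_{n\bmod q}f(n)e(-nx/q),\qquad \hat w(\xi)=\int w(u)e(-\xi u)\,du.$$
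Poisson summation gives
\begin{equation}\label{poisson}
\sum_nf(n)w(n)=q^{-1/2}\sum_{x\in\Z}\hat f(x)\hat w(-x/q).
\end{equation}
If $f=\prod_{p^k\|q}f_p$, with $f_p$ of period $p^k$, then $\hat f(x)=\prod\hat f_p(\omega_px)$, where $\omega_p$ is the inverse of $q/p^k$ modulo $p^k$.

The factors will be evaluated by stationary phase. The Legendre transform of $\phi$ is $\phi^*(\xi)=\phi(x(\xi))-\xi x(\xi)$, where $\phi'(x(\xi))=\xi$.

\begin{lem}\label{stat}
There are $\rho',\rho_1>0$, depending only on $\sigma$ and $\rho$, with the following properties. If $\phi$ is a $(\sigma,\rho,\eta)$-phase at $x_0$ with slope $\xi_0$, then $\phi^*$ is a $(1/\sigma,\rho',O(\eta))$-phase at $\xi_0$ with slope $-x_0$. The set $\mathcal D=D(x_0,\rho_1)\cap\Q_v$ satisfies $\phi'(\mathcal D)\subset D(\xi_0,\rho'/4)$.
\begin{enumerate}
\item Let $v=\infty$ and $T=|x_0\xi_0|\ge1$, and let $V$ be smooth and supported in $[1-\rho_1,1+\rho_1]$. Then, for any $K>0$,
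$$\int V(x/x_0)e(\phi(x)-\xi x)\,dx=\frac{|x_0|}{T^{1/2}}V_1(\xi/\xi_0)e(\phi^*(\xi))+O\Bigl(\frac{|x_0|}{(T+|x_0\xi|)^{K}}\Bigr).$$
Here $V_1$ is supported in $[1-\rho'/2,1+\rho'/2]$. The implied constant and the derivatives of $V_1$, including those in any parameters of $V$, are bounded in terms of $K$ and the derivatives of $V$.
\item Let $v=p$ and $\mathcal D=x_0+p^j\Z_p$, and suppose that $|4\phi''(x_0)|_p\ge p^{2j}$. Then $\phi'(\mathcal D)=\phi'(x_0)+\phi''(x_0)p^j\Z_p$ and
$$\int_{\mathcal D}e_p(\phi(x)-\xi x)\,dx=\varepsilon\,|\phi''(x_0)|_p^{-1/2}e_p(\phi^*(\xi))\mathbf 1_{\xi\in\phi'(\mathcal D)},$$
where $|\varepsilon|=1$ and $\varepsilon$ is independent of $\xi$. Under the same condition on $\phi''$, this also holds for any quadratic polynomial $\phi$ on any disc $x_0+p^j\Z_p$.
\end{enumerate}
\end{lem}

\begin{proof}
After rescaling we have $\phi'(x)^{-1/\sigma}=x+O(\eta)$ on a fixed disc about $1$. This map has an analytic inverse of the same shape on a smaller fixed disc. Thus $x(\xi)=\xi^{-1/\sigma}+O(\eta)$, and the first assertions follow from $(\phi^*)'=-x(\xi)$.

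Part 1 is the usual stationary phase expansion \cite[Theorems 7.7.1 and 7.7.5]{hormander}, which is uniform by (\ref{cauchy}).

For part 2, (\ref{cauchy}) shows that $\phi'/\phi''(x_0)$ is an isometry on $\mathcal D$, and that
$$\phi(x+z)=\phi(x)+\phi'(x)z+\tfrac12\phi''(x_0)z^2(1+E(z)),$$
where $E$ is analytic and $O(\rho_1)$ for $|z/x_0|_p\le\rho_1$. If $\xi=\phi'(x)$ with $x\in\mathcal D$, the isometric substitution $z\mapsto z(1+E(z))^{1/2}$ leaves the Gauss integral $\int_{p^j\Z_p}e_p(\frac12\phi''(x_0)z^2)\,dz$, whose modulus is $|\phi''(x_0)|_p^{-1/2}$. Otherwise $|\phi'(x)-\xi|_p$ has a constant value $p^{i+1}>|\phi''(x_0)|_pp^{-j}$ on $\mathcal D$. Then $i\ge j$, and the quadratic term lies in $\Z_p$ for $z\in p^i\Z_p$. The integral over each coset of $p^i\Z_p$ therefore vanishes.
\end{proof}

\section{Complete Sums}

We define a class of functions modulo $p^k$ which is preserved by both processes. It has parameters $\sigma,\rho,\eta$ and $c\ge1$. Implied constants may now depend on all four, except in the expression $O(\eta)$, where they depend only on $\sigma$ and $\rho$. The value of $c$ may be increased in each conclusion. A prime or prime power is \emph{large} if it exceeds a suitable constant depending on the parameters, and \emph{bounded} otherwise. The product of all bounded prime powers is $O(1)$.

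\subsection{Admissible Functions}

Call a polynomial $G(X,Y)$ \emph{proper} if the monomial $X^{\deg_XG}Y^{\deg_YG}$ occurs in it. The coefficient of this monomial is multiplicative, so factors of proper polynomials are proper. We consider four types of function $f$ modulo $p^k$, all with $|f|\le c$.

\begin{description}
\item[Sparse.] Here $k\le3$, and $f$ has period $p^2$ and is supported on one class modulo $p$.

\item[Trace.] Here $k=1$, and $f$ is the trace function of a geometrically irreducible middle-extension sheaf of weight $0$ and conductor at most $c$, in the sense of \cite{fkm}. Its slopes at $\infty$ are at most $1$, and it is not geometrically isomorphic to any Artin--Schreier sheaf $\cL_{\psi(bX)}$.

\item[Algebraic.] Here $k\in\{2,3\}$ and $p$ is odd. There is an irreducible proper $G\in\F_p[X,Y]$ of degree at most $c$ such that, at each $x_0$ in the support of $f$,
$$f(x_0+z)=f(x_0)e_p\bigl((\mu_0z+\tfrac12\mu_1z^2)/p^k\bigr)\qquad(z\in p\Z_p).$$
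Here $\mu_0,\mu_1\in\Z_p$ reduce to the first two coefficients of a nonconstant series $Y(Z)\in\F_p[[Z]]$ with $G(x_0+Z,Y(Z))=0$.

\item[Monomial.] Here $k\ge2$. Each $x_0$ in the support has $|x_0|_p\ge1/c$, and
$$f(x)=f(x_0)e_p(\phi(x)-\phi(x_0))\qquad(x\in D(x_0,\rho)\cap\Q_p)$$
for some $(\sigma,\rho,\eta)$-phase $\phi$ at $x_0$, whose slope satisfies $1/c\le|p^k\xi_0|_p\le c$. If $p>c$, and $\sigma=a/b$ in lowest terms, we also require that $x_0^a(p^k\xi_0)^b$ modulo $p$ be independent of $x_0$.
\end{description}

A \emph{twist} of $f$ is a function $zf(ux+s)e_p(s'x/p^k)$ with $|z|\le c$, $u\in\Z_p^\times$ and $s,s'\in\Z_p$. A function modulo $p^k$ is \emph{admissible} if it is a sum of at most $c$ twists of functions of these types. When $p^k\le c$, every function bounded by $c$ is also called admissible. A function is \emph{regular} if $p^k$ is large and it is a twist of one of the following: a trace function, an algebraic function with every $\mu_1$ a unit, or a monomial function with $k\ge4$.

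For large $p$ the discs in the monomial case are the classes modulo $p$. By (\ref{cauchy}), a function with the monomial local description and slopes $|\xi_0|_p\asymp p^j$ has period
\begin{equation}\label{period}
p^{\max(j,1)}\ \ (p\text{ large}),\qquad p^{\max(j,0)+O(1)}\ \ (p\text{ bounded}).
\end{equation}
For bounded $p$, admissibility is unaffected when the exponent is increased by $O(1)$. We shall make such changes freely, since they alter a modulus only by a bounded factor.

\begin{lem}\label{decomp}
Let $p^k$ be large. Every monomial function is regular. Every admissible function is a sum of $O(1)$ regular functions and twists of sparse functions.
\end{lem}

\begin{proof}
Suppose that $f$ is monomial and $k\le3$, so that $p$ is large. By (\ref{cauchy}), the terms of degree at least $3$ in $\phi(x_0+z)$ have absolute value less than $p$ for $z\in p\Z_p$, and so lie in $\Z_p$. Also $p^k\phi'(x_0)\equiv p^k\xi_0$ and $p^k\phi''(x_0)\equiv-\sigma p^k\xi_0/x_0\pmod p$. Thus $f$ is algebraic, with $G=X^aY^b-\text{const}$ and $Y(Z)=\mu_0(1+Z/x_0)^{-\sigma}$, and $\mu_1$ is a unit.

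Now let $f$ be algebraic. If $p\mid\mu_1$, then $G$ and $\partial G/\partial X$ both vanish at $(x_0,\mu_0)$. Since $Y(Z)$ is nonconstant, $G$ involves $X$. As $p$ is large, the two polynomials are coprime, and they have $O(1)$ common zeros. On each class $x_0+p\Z_p$ with $p\mid\mu_1$, the function $f$ is a constant times an additive character, because $k\le3$.
\end{proof}

\subsection{Fourier Transforms}

We use the following results of Deligne and Laumon; see \cite[Sections 7.3 and 7.4]{katz}, and \cite[Section 8]{fkm} for the conductors. Let $f$ be the trace function of a geometrically irreducible middle-extension sheaf $\cF$ of weight $0$ which is not geometrically of the form $\cL_{\psi(bX)}$. Then $-\hat f$ is the trace function of another such sheaf $\hat\cF$, whose conductor is bounded in terms of that of $\cF$. If $\cF$ has no slope greater than $1$ at $\infty$, the same is true of $\hat\cF$, and the rank of $\hat\cF$ is the sum of the drops and Swan conductors of $\cF$ at finite points. In particular, \emph{a sheaf in our trace class has a finite singularity}.

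\begin{lem}\label{fourier}
If $f$ is regular then $\hat f$ is admissible, with parameters $1/\sigma$, $\rho''$ and $O(\eta)$, where $\rho''$ depends only on $\sigma$ and $\rho$.
\end{lem}

\begin{proof}
The transform of a twist is a twist of the transform, and trace functions were dealt with above. In the other cases we split the support into discs and apply part 2 of Lemma \ref{stat} to
$$\hat f(x)=p^{k/2}\int_{\Z_p}f(u)e_p(-ux/p^k)\,du.$$
Each disc contributes a bounded function supported on one disc.

In the algebraic case the class $x_0+p\Z_p$ contributes a constant times
$$e_p\Bigl(-\frac{xx_0+(x-\mu_0)^2/(2\mu_1)}{p^k}\Bigr)\mathbf 1_{x\equiv\mu_0\ (\mathrm{mod}\ p)}.$$
Inverting the series $Y(Z)-\mu_0$ shows that $-x_0$ and $-1/\mu_1$ begin a series on the proper curve $G(-Y,X)=0$. Each $\mu_0$ modulo $p$ arises from at most $c$ classes $x_0$. We can therefore sort the contributions into $O(1)$ algebraic functions.

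In the monomial case the contributions have the monomial local description, with phase $\phi^*(x/p^k)$. For bounded $p$ there are $O(1)$ discs. For large $p$ the congruence in the definition shows that each image disc arises at most $a$ times, and it supplies the corresponding congruence for $\hat f$.
\end{proof}

\subsection{Products and Differences}

\begin{lem}\label{product}
Let $f_1$ and $f_2$ be functions modulo $p^k$. Then $f_1\overline{f_2}$ is admissible in either of the following cases.
\begin{enumerate}
\item They are trace functions, and $\cF_1$ is not geometrically isomorphic to any $\cF_2\otimes\cL_{\psi(bX)}$.
\item They are algebraic, and $G_1(X,Y+b)$ is not proportional to $G_2(X,Y)$ for any $b\in\F_p$.
\end{enumerate}
\end{lem}

\begin{proof}
In the first case, $f_1\overline{f_2}$ is the sum of the trace functions of the arithmetically irreducible constituents of $\cF_1\otimes\cF_2^\vee$, apart from $O(1)$ points, which give sparse functions. These constituents have weight $0$, bounded conductor and slopes at most $1$ at $\infty$. By Clifford theory, each is either geometrically irreducible or induced from a proper extension of $\F_p$. In the latter case its trace vanishes on the lisse points of $\F_p$. By geometric semisimplicity and Schur's lemma, none is geometrically $\cL_{\psi(bX)}$.

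In the second case the product has the required local form, with series $Y_1-Y_2$. If this series were a constant $b$, the irreducible polynomials $G_1(X,Y+b)$ and $G_2(X,Y)$ would both vanish at $(x_0+Z,Y_2(Z))$, and so would be proportional. The series lies on the curve defined by
$$G(X,Y)=\operatorname{Res}_{Y'}\bigl(G_1(X,Y'+Y),G_2(X,Y')\bigr).$$
Let $G_i$ have bidegree $(a_i,b_i)$, and let $g_i(Y)$ be its coefficient of $X^{a_i}$, so that $\deg g_i=b_i\ge1$. Then $G$ has bidegree at most $(a_1b_2+a_2b_1,b_1b_2)$. Its coefficient of $X^{a_1b_2+a_2b_1}$ is $\operatorname{Res}_{Y'}(g_1(Y'+Y),g_2(Y'))$, which has degree $b_1b_2$. Hence $G$ is proper. It remains to sort the classes $x_0$ according to the irreducible factor of $G$ on which the series lies.
\end{proof}

Write $\Delta_hf(x)=f(x+h)\overline{f(x)}$.

\begin{lem}\label{diff}
Let $f$ be regular modulo $p^k$.
\begin{enumerate}
\item Suppose that $k\le3$. If $p\nmid h$ then $\Delta_hf$ is admissible. If $p\mid h$ then it has period $p^2$.
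\item Suppose that $k\ge4$ and $|h|_p=p^{j-k}\le\eta/c$. Then $\Delta_hf$ has the period (\ref{period}). It is admissible to that modulus, with parameters $\sigma+1$, $\rho/4$ and $O(\eta)$, provided that $j\ge2$ or $p$ is bounded.
\end{enumerate}
\end{lem}

\begin{proof}
We may ignore the twist. Part 2 follows from Lemma \ref{phasediff}. The case $p\mid h$ of part 1 follows from the local formula for $f$.

If $p\nmid h$ we use Lemma \ref{product}. Should its hypothesis fail for a trace function, the set of finite singularities would be invariant under translation by $h$. This set is nonempty and has fewer than $p$ elements, so that is impossible. For an algebraic function, the coefficient of the top power of $Y$ in $G$ would be invariant under $X\mapsto X+h$. Since $G$ is proper, this coefficient has degree $\deg_XG\in[1,p)$, so that is also impossible.
\end{proof}

\section{Proof of Theorem \ref{charthm}}

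A \emph{weight of length $N\ge1$ and height $T$} is a function
$$w(x)=V\bigl((x-M)/x_0\bigr)\,e\bigl(\alpha x+\phi(x-M)\bigr),\qquad |x_0|=N,$$
where $M$ and $\alpha$ are real, $V$ is supported in $[1-\rho/2,1+\rho/2]$, and $V^{(i)}\ll_i1$. Either $\phi=0$ and $T=1$, or $\phi$ is a real $(\sigma,\rho,\eta)$-phase at $x_0$ with slope $\xi_0$ and $T=\max(1,|x_0\xi_0|)$. By a partition of unity we may shorten the support by any fixed factor.

Given $y\ge2$, we write $X\prec X'$ for $X\ll y^{O(1)}\fq^\epsilon X'$, where the exponent of $y$ depends only on the pair in question. We put $q^\circ=\prod_{p^k\|q}p^{\min(k,3)}$. The induction requires us to allow some arbitrary local factors, which will be removed by differencing before any Fourier transform is taken.

\begin{prop}\label{main}
Let $(\kappa,\lambda)$ be a van der Corput pair, and let $\eta$ be sufficiently small in terms of the pair, $\sigma$ and $\rho$. Let $q=q_0q_1$ with $(q_0,q_1)=1$, and let $f=\prod_{p^k\|q}f_p$. For $p\mid q_0$, suppose that $p\le y$ and that $f_p$ is admissible modulo $p^k$. For $p\mid q_1$, suppose that $f_p$ has period $p^k\le y$ and $|f_p|\le c$. Let $w$ be a weight of length $N$ and height $T$, put $\fq=qT$, and assume that
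\begin{equation}\label{core}
q_1=1\qquad\text{or}\qquad N^2\le cq_0^\circ.
\end{equation}
Then
\begin{equation}\label{mainbound}
\sum_nf(n)w(n)\prec\fq^\kappa N^{\lambda-\kappa}+N\fq^{-1/3}.
\end{equation}
If $f_p$ is regular for every large $p^k\|q_0$, the last term may be replaced by $N\fq^{-1/2}$.
\end{prop}

Denote this statement, for all values of the parameters, by $E(\kappa,\lambda)$. Denote its restriction to $N^2\le c\fq$ by $E^-(\kappa,\lambda)$. That range includes all cases with $q_1>1$, and in it the last term of (\ref{mainbound}) is redundant. We shall prove that
\begin{enumerate}
\item[(B)] if $\lambda-\kappa\ge\frac12$, then $E^-(\kappa,\lambda)$ implies both $E(\kappa,\lambda)$ and $E(B(\kappa,\lambda))$;
\item[(A)] $E(\kappa,\lambda)$ implies $E^-(A(\kappa,\lambda))$.
\end{enumerate}
This suffices, because $E^-(0,1)$ is trivial, $B^2$ is the identity, and every pair in the image of $A$ has $\lambda-\kappa\ge\frac12$.

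\subsection{Reduction to Regular Factors}

In proving $E$ or $E^-$ for a given pair, we may assume that $f_p$ is regular for all $p\mid q_0$. To see this, first remove the bounded prime powers by splitting the sum into $O(1)$ progressions. By Lemma \ref{decomp}, at the cost of a factor $O(1)^{\omega(q)}\ll q^\epsilon$, each remaining factor is either regular or a twist of a sparse function.

Let $q_2$ be the product of the prime powers of the second kind, let $d$ be its radical, and put $m=(q_2,d^2)$. Then $m\le q_2\le\min(m^2,d^3)$. The sum is supported on one class modulo $d$, which we split into $m/d$ classes modulo $m$. On each of these, the sparse factors contribute a constant times an additive character, and we absorb that character in $w$.

Suppose that $N\ge m$. Each new sum has regular factors, modulus $q/q_2$, length $N/m$ and height $T$. Neither $N^2/\fq$ nor $N^2/q_0^\circ$ has increased. The regular case therefore gives a total
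$$\prec\frac md\Bigl\{\Bigl(\frac{\fq}{q_2}\Bigr)^\kappa\Bigl(\frac Nm\Bigr)^{\lambda-\kappa}+\frac Nm\Bigl(\frac{q_2}{\fq}\Bigr)^{1/3}\Bigr\}\le\fq^\kappa N^{\lambda-\kappa}+N\fq^{-1/3},$$
since $m/d\le m^{1/2}\le m^\lambda$. If instead $N<m$, there are $O(N/d+1)=O(N^{1/2})$ terms. This is acceptable because $N\le\fq$.

\subsection{Proof of (B)}

The first term of (\ref{mainbound}) for $B(\kappa,\lambda)$ is $(\fq/N^2)^{\lambda-\kappa-1/2}$ times that for $(\kappa,\lambda)$. Both claims thus follow from $E^-(\kappa,\lambda)$ when $N^2\le c\fq$. In the remaining range $q_1=1$, and it is enough to treat $B(\kappa,\lambda)$.

We apply (\ref{poisson}). The factors of $\hat f$ are admissible by Lemma \ref{fourier}. If $T>\fq^\epsilon$, Lemma \ref{stat} expresses $\hat w(-x/q)$, up to a negligible error, as $NT^{-1/2}$ times a sum of $O(1)$ weights of length $\asymp\fq/N$ and height $\asymp T$. If $T\le\fq^\epsilon$, we integrate by parts and use a partition of unity. This gives $N$ times a sum of $O(\fq^{2\epsilon})$ weights of length $q/N$ and height $1$.

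In either case $E^-(\kappa,\lambda)$ applies to the dual sums, unless their length is less than $1$, when we bound them trivially. We obtain
$$\sum_nf(n)w(n)\prec\frac N{\fq^{1/2}}\bigl(\fq^\kappa(\fq/N)^{\lambda-\kappa}+1\bigr)=\fq^{\lambda-1/2}N^{1+\kappa-\lambda}+N\fq^{-1/2},$$
as required.

\subsection{Proof of (A)}

We may assume that $\kappa>0$, since the only pair with $\kappa=0$ is $(0,1)=A(0,1)$. Define $Q_0$ by
$$Q_0^{1+\kappa}=\fq^\kappa N^{\lambda-\kappa}.$$
We must show that the square of the sum is $\prec NQ_0$. This is trivial unless $Q_0\le N$, so we may assume that $\fq\le N^C$, where $C$ depends only on the pair. From $N^2\le c\fq$ and (\ref{pairs}) we also have $Q_0\gg N^{1/2}$.

\emph{Making room for the shifts.} As long as $q_0^\circ>N^2y^3$, we transfer from $q_0$ to $q_1$ a prime power $p^k\|q_0$ whose exponent is least. At that moment the radical of $q_0$ exceeds $N^{2/3}$, so $N^{2k/3}\le q\le N^C$. Thus $p^k\le y^{O(1)}$, and (\ref{core}) is preserved. We may therefore suppose that $q_0^\circ\le N^2y^3$.

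Let $R$ be the product of the primes with $p^4\mid q_0$. Then $R^4\le\fq$ and $(R/y)^{3/2}\le N$. If $R\ge y$, it follows from (\ref{pairs}) that
$$Q_0^{1+\kappa}\ge(R/y)^{4\kappa+\frac32(\lambda-\kappa)}\ge(R/y)^{1+\kappa}.$$
Hence $R\le yQ_0$ in all cases.

\emph{Choosing the step.} Start with $Q_f=\prod_{p\mid R}p^{j_p}$, where $j_p$ is least such that $p^{-j_p}\le\eta/c$. This product is $O(R)$. As each $p^k\|q_0$ is large, every $p\mid R$ has exponent at least $3$ in $r=q/Q_f$.

While $Q_f<Q_0$, we enlarge $Q_f$ by factors of size $y^{O(1)}$. We first use the whole prime powers of $q_1$, and only then turn to $q_0$. A prime power of $q_0$ with $k\le3$ is taken whole. A prime dividing $R$ is taken one power at a time, except that its last three powers are taken together. If $q$ is exhausted before $Q_0$ is reached, put $Q_\infty=Q_0/q$; otherwise put $Q_\infty=1$. Then $1\le Q_\infty\ll T$, and
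$$Q_0\le Q:=Q_fQ_\infty\prec Q_0.$$

\emph{Differencing.} Put $H=\lfloor\eta N/Q\rfloor$. If $H=0$, the trivial bound suffices. Otherwise we apply Lemma \ref{vdc} with period $Q_f$, which removes the factors at the primes not dividing $r$. The term $h=0$ contributes $\prec NQ$.

Let $0<|h|<H$. By Lemma \ref{phasediff}, $\Delta_{Q_fh}w$ is a weight of length $N$ whose height $T_h$ satisfies
$$\frac{|h|}H\,\frac T{Q_\infty}\ll T_h\ll\frac T{Q_\infty}.$$
Let $p\mid q_0$ with $p^j\|r$, $j\ge1$, and let $p^i\|h$. For large $p$, Lemma \ref{diff} describes $\Delta_{Q_fh}f_p$ as follows.
\begin{itemize}
\item If $i=0$, or if $j-i\ge3$, it is admissible modulo $p^{j-i}$.
\item Otherwise it has period $p^2$, and so is a sum of $p$ sparse functions modulo $p^{\min(j,3)}$.
\end{itemize}
For bounded $p$ it is admissible to a modulus $p^{\max(j-i,3)+O(1)}$, whose exponent we take to be at least $3$.

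The differenced sum thus splits into $d$ sums to a modulus $r'\ll r$, where $dr/r'\ll(h,r)$. If any prime of $q_1$ still divides $r$, then no prime of $q_0$ has been removed and $q_0^\circ$ is unchanged. So (\ref{core}) continues to hold. By $E(\kappa,\lambda)$, the differenced sum is
$$\prec(h,r)\Bigl\{(\fq/Q)^\kappa N^{\lambda-\kappa}+N\Bigl(\frac{QH}{\fq|h|}\Bigr)^{1/3}\Bigr\}.$$
Since $\sum_{0<h<H}(h,r)(H/h)^{1/3}\ll Hq^\epsilon$, we conclude that
$$\Bigl|\sum_nf(n)w(n)\Bigr|^2\prec NQ+N(\fq/Q)^\kappa N^{\lambda-\kappa}+N^2(Q/\fq)^{1/3}.$$
The first two terms are $\prec NQ_0$. The third is $O(NQ)$, because $Q^2\fq\gg N^3$. This proves (A), and with it Proposition \ref{main}.

\subsection{Characters}

Let $\chi_p$ be primitive modulo a large $p^k$. If $k=1$, it is the trace function of a nontrivial Kummer sheaf. If $k\ge2$, Postnikov's formula gives
\begin{equation}\label{post}
\chi_p(x)=e_p(\gamma_p\log x)\quad\text{for }|x-1|_p\le\tfrac13,\qquad|\gamma_p|_p=p^k,
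\end{equation}
so that $\chi_p$ is monomial with $\sigma=1$. In both cases it is regular.

On the integers, the indicator function of $(M,M+N]$ has the form $w(n)\int_0^1K(\beta)e(\beta n)\,d\beta$. Here $w$ is a sum of $O(1)$ weights of length $N$ and height $1$, and $\int_0^1|K|\ll\log2N$. For primitive $\chi$ and $N\le q$, Proposition \ref{main} with $y=q^\delta$ now gives Theorem \ref{charthm}, including the additive twist, since $Nq^{-1/2}\le N^{1/2}\le q^\kappa N^{\lambda-\kappa}$. For a general nonprincipal $\chi$, we pass to the inducing primitive character by M\"obius inversion and discard complete periods.

\section{Theorem \ref{Lthm}: First Steps}

Put $T=1+|t|$ and $y=\max(2,\fq^\delta)$. We use the pair
$$(\kappa,\lambda)=BABA\bigl(\tfrac{11}{82},\tfrac{57}{82}\bigr)=\bigl(\tfrac{52}{243},\tfrac{50}{81}\bigr)$$
and the parameters $P=\fq^{341/1064}$ and $\Lambda=\fq^{41/1064}$. These satisfy
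\begin{equation}\label{params}
\fq=P^3\Lambda,\qquad P^{2\kappa}(P\Lambda)^{\lambda-\kappa}=P/\Lambda,\qquad\Lambda^4\le P.
\end{equation}
By the approximate functional equation \cite[Theorem 5.3 and Proposition 5.4]{ik} and a partition of unity, it is enough to prove that
\begin{equation}\label{goal}
S_V:=\sum_n\chi(n)n^{-it}V(n/N)\prec(NP)^{1/2}
\end{equation}
for $N\le\fq^{1/2+\epsilon}$, where $V$ is supported in $[1,2]$ and $V^{(i)}\ll_i1$. We may assume that $\fq$ is large. From now on $\eta$ is a sufficiently small absolute constant.

\subsection{Amplification}

Let $j_p$ be least with $p^{-j_p}\le\eta$. The product of $p^{\min(j_p,k)}$ over those $p^k\|q$ with $k\ge3$ is $O(q^{1/3})=O(P\Lambda)$. Enlarging it one prime at a time, and using $T$ if $q$ is exhausted, we find a multiple $Q_f\mid q$ of this product and a real $Q_\infty\in[1,T]$ with
$$P\Lambda\le Q:=Q_fQ_\infty\ll yP\Lambda.$$
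Put $r=q/Q_f$, $U=\Lambda N$ and $H=\lfloor\eta U/Q\rfloor$. If $H=0$ then (\ref{goal}) is trivial, so suppose that $H\ge1$. Write $\chi=\chi_0\chi_1$, where $\chi_0=\prod_{p\mid r}\chi_p$. Then $\chi_1$ has period $Q_f$.

Let $\mathcal P$ be the set of primes in $[\Lambda,2\Lambda]$ which do not divide $q$, so that $|\mathcal P|\gg\Lambda/\log\Lambda$. With $z_\ell=\overline{\chi(\ell)}\ell^{it}$, multiplicativity gives
$$|\mathcal P|\,S_V=\sum_u\chi_1(u)\cdot\chi_0(u)u^{-it}\sum_{\ell\in\mathcal P,\ \ell\mid u}z_\ell V\Bigl(\frac u{\ell N}\Bigr).$$
By Lemma \ref{vdc},
$$\Lambda^2|S_V|^2\prec Q(U+|\Sigma|),\qquad\Sigma=\sum_{0<h<H}\Bigl(1-\frac hH\Bigr)\sum_{\ell_1,\ell_2\in\mathcal P}z_{\ell_1}\overline{z_{\ell_2}}\,C(h,\ell_1,\ell_2).$$
Here, with $s=Q_fh$ and $F_h=\Delta_s\chi_0$,
$$C(h,\ell_1,\ell_2)=\sum_{\ell_1\mid u+s,\ \ell_2\mid u}F_h(u)w(u),\qquad w(u)=\Bigl(1+\frac su\Bigr)^{-it}V\Bigl(\frac{u+s}{\ell_1N}\Bigr)\overline{V\Bigl(\frac u{\ell_2N}\Bigr)}.$$
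Thus (\ref{goal}) will follow from
\begin{equation}\label{sigma}
\Sigma\prec U.
\end{equation}

Write $h=dh'$, where $d\mid r^\infty$ and $(h',r)=1$. There are $O(\fq^\epsilon)$ possible values of $d$. We may therefore fix $d$, and restrict $h$ to a range $[H_1,2H_1)$ with $H_1<H$. Put $s_0=Q_fd$. For $p\mid r$ with $p^k\|q$, put $j=j(p)=k-\operatorname{ord}_ps_0$. The function $\Delta_{s_0}\chi_p$ has period $p^{\max(j,1)}$, and we write $W_p$ for its Fourier transform to that modulus. Let
$$r_d=\prod_{p\mid r}p^{\max(j,1)},\qquad r^*=\prod_{j(p)\ge1}p^j=\frac r{(r,d)},\qquad m=\frac{r_d}{r^*},$$
$$T_1=1+\frac{|t|Q_fH_1}U,\qquad L=\frac{H_1r_dT_1\Lambda^2}{dU}.$$
We have $TH_1/(Q_\infty H)\ll T_1\ll T/Q_\infty$ and $rT/Q_\infty=\fq/Q$. Consequently
\begin{equation}\label{sizes}
r_dT_1\ll P^2,\qquad\frac{H_1}{dH}P^2\prec r^*T_1,\qquad L\ll\frac{H_1}{dH}P\Lambda.
\end{equation}

\subsection{The Local Transforms}

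At any place, $\phi(u)=\gamma\log(1+s/u)$ is a phase with $\sigma=2$ wherever $|s/u|_v\le\eta$, by Lemma \ref{phasediff}. Substitute $z=\frac s{2u}(1+s/u)^{-1/2}$, so that $u=\frac s2(\sqrt{1+z^2}/z-1)$. The equation $\phi'(u)=\xi$ and the Legendre transform then become
\begin{equation}\label{atk}
z^2=-\frac{s\xi}{4\gamma},\qquad\phi^*(\xi)=\gamma\Phi(z),
\end{equation}
where
$$\Phi(z)=2\operatorname{arsinh}z+2z\sqrt{1+z^2}-2z^2,\qquad\Phi'(z)=4\sqrt{1+z^2}-4z.$$

If $j\le0$, then $\Delta_{s_0}\chi_p$ is the indicator function of the units. Hence $W_p(x)$ depends only on $(p,x)$ and is at most $p^{-1/2}(p,x)$ in modulus. If $j\ge1$ and $p^j$ is bounded, then $W_p\ll1$ trivially. If $j\ge1$ and $p^j$ is large, there are three cases, and in each of them $W_p\ll1$.

\begin{enumerate}
\item[(a)] $j=1$. Then $\Delta_{s_0}\chi_p$ is the trace function of $\mathcal G=\cL_{\chi_p((X+s_0)/X)}$ if $p\nmid s_0$. If $p\mid s_0$, then by (\ref{post}) it is the trace function of $\mathcal G=\cL_{\psi(g/X)}$ for some $g\ne0$. So $-W_p$ is in the trace class, with sheaf $\hat{\mathcal G}$.

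\item[(b)] $j\ge2$ and $p\nmid s_0$. Our choice of $Q_f$ forces $k=j=2$. By (\ref{post}), $\Delta_{s_0}\chi_p$ is algebraic, with polynomial $X(X+s_0)Y+g$ for some $g\neq0$. By the proof of Lemma \ref{fourier}, its regular part contributes to $W_p$ a sum of $O(1)$ algebraic functions with polynomial $XY(Y-s_0)+g$. Each of the $O(1)$ other classes contributes a bounded function supported on one class modulo $p$, because $k=2$.

\item[(c)] $j\ge2$ and $p\mid s_0$. Then $|s_0|_p\le\eta$. Lemma \ref{stat} and (\ref{atk}) give
$$W_p(x)=\sum_{z\in\Q_p,\ z^2=-s_0x/(4\gamma_pp^j)}\varepsilon(z)e_p(\gamma_p\Phi(z)).$$
Here $\varepsilon$ is bounded, supported on $|2z|_p=|s_0|_p$, and constant on the discs $D(z_0,\rho)\cap\Q_p$ for an absolute $\rho$.
\end{enumerate}

\subsection{Poisson Summation}

Let $\ell$ be the least common multiple of $\ell_1$ and $\ell_2$. We have $F_h(u)=F_d(\overline{h'}u)$. If $\ell_1\ne\ell_2$, the divisibility conditions on $u$ say that $u\equiv h'u_0\pmod\ell$, with $u_0$ independent of $h'$. If $\ell_1=\ell_2$, they force $\ell\mid h$ and say that $\ell\mid u$. Hence (\ref{poisson}), to modulus $r_d\ell$, gives
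\begin{equation}\label{dual}
C(h,\ell_1,\ell_2)=\frac1{\ell r_d^{1/2}}\sum_xe(\alpha_{\ell_1,\ell_2}n)\,\hat w\Bigl(\frac{-x}{r_d\ell}\Bigr)\prod_{p\mid r}W_p(\omega_pn/\ell),\qquad n=h'x.
\end{equation}
The real number $\alpha_{\ell_1,\ell_2}$ is independent of $h'$ and $x$, and the units $\omega_p$ depend only on $r_d$.

Up to a negligible error we may write
\begin{equation}\label{arch}
\hat w\Bigl(\frac{-x}{r_d\ell}\Bigr)=UT_1^{-1/2}\,\Omega_{h,x}\Bigl(\frac{\ell_1}\Lambda,\frac{\ell_2}\Lambda\Bigr)W_\infty(n/\ell).
\end{equation}
Here $\Omega_{h,x}$ and its derivatives of order at most $4$ are $\prec1$, and only $|x|\prec r_d\ell T_1/U$ need be kept. If $T_1\le\fq^\epsilon$, this follows by partial integration, with $W_\infty=1$. Otherwise it follows from Lemma \ref{stat} and (\ref{atk}), with $\gamma_\infty=-t/(2\pi)$ and
$$W_\infty(n/\ell)=e(\gamma_\infty\Phi(z)),\qquad z=\Bigl(\frac{s_0n}{4\gamma_\infty r_d\ell}\Bigr)^{1/2}.$$
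In that case $\gamma_\infty n>0$ and $z\ll\eta$ on the support of $\Omega_{h,x}$.

By (\ref{sizes}), the terms with $x=0$ contribute to $\Sigma$ an amount
$$\prec\frac{H_1}d\,\frac U{(r^*T_1)^{1/2}}\prec\frac{UH}P\prec U,$$
since $H\le N/P\prec P$. When $\ell_1=\ell_2$, the terms with $x\ne0$ in (\ref{dual}) have total $\prec(r_dT_1)^{1/2}\ll P$. There are $\prec H$ pairs $(h,\ell_1)$ with $\ell_1\mid h$, so these terms contribute $\prec HP\le U$.

In the remaining terms $\ell=\ell_1\ell_2$. We multiply $\Omega_{h,x}$ by a fixed cutoff and expand it in a Fourier series in its two variables. The coefficient of index $\mathbf i\in\Z^2$ is $\prec(1+|\mathbf i|)^{-3}$, so this separates $(\ell_1,\ell_2)$ from $(h,x)$. Collecting the terms with a given $n=h'x$, we are left with expressions
\begin{equation}\label{bilinear}
\frac U{\Lambda^2(r_dT_1)^{1/2}}\sum_{0<|n|\prec L}\beta_n\sum_{\ell_1\ne\ell_2}b_{\ell_1,\ell_2}e(\alpha_{\ell_1,\ell_2}n)\Psi(n/\ell),
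\end{equation}
where $|b_{\ell_1,\ell_2}|\le1$ and
$$\Psi(n/\ell)=W_\infty(n/\ell)\prod_{p\mid r^*}W_p(\omega_pn/\ell).$$
The factors at $p\mid m$ have been absorbed in $\beta_n$. Thus $\beta_n\prec m^{-1/2}(m,n)$, and $\sum|\beta_n|^2\prec L$.

\begin{lem}\label{sieve}
Let $J=\pm[L_1,2L_1]$, with $1\le L_1\prec L$, be an interval meeting the support of $\beta$. Then
$$\sum_{n\in J}\Bigl|\sum_{\ell_1\ne\ell_2}b_{\ell_1,\ell_2}e(\alpha_{\ell_1,\ell_2}n)\Psi(n/\ell)\Bigr|^2\prec P\Lambda^3.$$
\end{lem}

Granting the lemma, Cauchy's inequality shows that (\ref{bilinear}) is
$$\prec\frac U{\Lambda^2}\Bigl(\frac{LP\Lambda^3}{r_dT_1}\Bigr)^{1/2}=U\Bigl(\frac{H_1P\Lambda}{dU}\Bigr)^{1/2}\le U.$$
This gives (\ref{sigma}), and hence Theorem \ref{Lthm}.

\section{Proof of Lemma \ref{sieve}}

Majorise the indicator function of $J$ by a smooth $V_0(n/L_1)$, supported where $|n|\asymp L_1$ and $n$ has the sign of $J$, and expand the square. Write $\ell=\ell_1\ell_2$ and $\ell'=\ell_1'\ell_2'$. There are $O(\Lambda^2)$ terms with $\ell=\ell'$, and they contribute $\prec\Lambda^2L\ll P\Lambda^3$. For $\ell\ne\ell'$ we claim that, uniformly in $\alpha$,
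\begin{equation}\label{gram}
\sum_nV_0(n/L_1)e(\alpha n)\Psi(n/\ell)\overline{\Psi(n/\ell')}\prec(\ell^2-\ell'^2,r)\,P/\Lambda.
\end{equation}
This is enough, because
$$\sum_{\ell\ne\ell'}(\ell^2-\ell'^2,r)\ll\Bigl(\sum_{0<a\le8\Lambda^2}(a,r)\Bigr)^2\prec\Lambda^4.$$

To prove (\ref{gram}) we examine
$$f_p(n)=W_p(\omega_pn/\ell)\overline{W_p(\omega_pn/\ell')}$$
for each $p^j\|r^*$. If $p^j$ is bounded, then $f_p$ is admissible.

In cases (a) and (b), if $p\mid\ell^2-\ell'^2$, we regard $f_p$ as a sum of $p$ sparse functions. If $p\nmid\ell^2-\ell'^2$, we check that Lemma \ref{product} makes $f_p$ admissible.

Suppose that its hypothesis fails in case (a). By Fourier inversion, the pullbacks of $\mathcal G$ under $X\mapsto\ell X$ and $X\mapsto\ell'X$ are then geometrically translates of one another. For the Kummer sheaf, the sets of finite singularities $\{0,-s_0/\ell\}$ and $\{0,-s_0/\ell'\}$ must be translates, so $\ell\equiv\pm\ell'\pmod p$. For $\cL_{\psi(g/X)}$, the translation must be trivial, and then $\ell\equiv\ell'\pmod p$. Both conclusions contradict $p\nmid\ell^2-\ell'^2$.

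In case (b), any product involving one of the exceptional classes is sparse. The other parts of $W_p(\omega_pn/\ell)$ have polynomial $XY(\ell Y/\omega_p-s_0)+g$. Its coefficient of $X$ has the roots $0$ and $\omega_ps_0/\ell$, and the same comparison applies.

In case (c), $f_p$ vanishes unless $\ell/\ell'$ is a square in $\Q_p$. If it is a square, then
$$f_p(n)=\sum_{\nu^2=\ell/\ell'}\ \sum_{z^2=\tau n}\varepsilon(z)\overline{\varepsilon(\nu z)}\,e_p\bigl(\gamma_p(\Phi(z)-\Phi(\nu z))\bigr),$$
with $\tau$ independent of $n$. On the support we have $|n|_p\asymp1$ and $|z|_p\ll\eta$. Fix $\nu$, and fix a branch of $z=(\tau n)^{1/2}$ on each small disc. The coefficient of $z^i$ in $\Phi'(z)-\nu\Phi'(\nu z)$ contains the factor $1-\nu^{i+1}$. Therefore, uniformly in $\nu$,
\begin{equation}\label{slope}
\frac{d}{dn}\,\gamma_p\bigl(\Phi(z)-\Phi(\nu z)\bigr)=2\gamma_p(1-\nu)\frac zn\bigl(1+O(\eta)\bigr).
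\end{equation}
We thus have a $(\frac12,\rho,O(\eta))$-phase at each point $n_0$ of the support, with $\rho$ absolute. Its slope is $\xi_0=2\gamma_p(1-\nu)z(n_0)/n_0$, so $n_0\xi_0^2$ is independent of $n_0$.

If $|1-\nu|_p=p^{-i}$, then $p^i\mid\ell-\ell'$ and $|\xi_0|_p\asymp p^{j-i}$. By (\ref{period}), each of the $O(1)$ terms of $f_p$ is admissible to a modulus $\asymp p^{\max(j-i,0)}$, unless $p$ is large and $j-i\le1$. In that event it has period $p$, and we regard it as a sum of $p$ sparse functions modulo $p^2$.

At infinity, suppose first that $T_1>\fq^\epsilon$. Then (\ref{slope}) holds with $\gamma_\infty$ in place of $\gamma_p$ and $\nu=(\ell/\ell')^{1/2}>0$. Here $|\gamma_\infty z|\asymp T_1$ and $\Lambda^{-2}\ll|1-\nu|\ll1$. The archimedean factor in (\ref{gram}) is therefore a sum of $O(1)$ weights of length $\asymp L_1$ and height $T'$, where $T_1\Lambda^{-2}\prec T'\ll T_1$. If $T_1\le\fq^\epsilon$, the same is true with $T'=1$.

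Altogether, the sum in (\ref{gram}) splits into $O(d'\fq^\epsilon)$ sums with admissible factors, each to a modulus $r'\ll r^*$. Prime by prime, the number of sparse pieces times the drop in the modulus is at most $(\ell^2-\ell'^2,p^j)$, up to a constant at the bounded primes. Grouping the sums according to the choices of $\nu$, we may therefore take $d'r^*/r'\ll(\ell^2-\ell'^2,r)$ in each group.

We apply Proposition \ref{main} with $\sigma=\frac12$ and $q_1=1$; this is what determines $\eta$. By (\ref{sizes}), the sum in (\ref{gram}) is
$$\prec(\ell^2-\ell'^2,r)\Bigl\{P^{2\kappa}(P\Lambda)^{\lambda-\kappa}+L\Bigl(\frac{\Lambda^2}{r^*T_1}\Bigr)^{1/3}\Bigr\}.$$
The first term in braces equals $P/\Lambda$, by (\ref{params}). The second is $\prec P\Lambda(\Lambda/P)^{2/3}$ by (\ref{sizes}), and this is at most $P/\Lambda$ because $\Lambda^4\le P$. This proves (\ref{gram}) and the lemma.

\begin{thebibliography}{99}

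\bibitem{bourgain} J.~Bourgain. Decoupling, exponential sums and the Riemann zeta function. {\em J. Amer. Math. Soc.}, 30:205--224, 2017.

\bibitem{burgess} D.~A. Burgess. On character sums and $L$-series. II. {\em Proc. London Math. Soc. (3)}, 13:524--536, 1963.

\bibitem{chang} M.-C. Chang. Short character sums for composite moduli. {\em J. Anal. Math.}, 123:1--33, 2014.

\bibitem{cgz} T.~Cochrane, A.~Granville, and J.~Zheng. Mixed incomplete character sums of rational functions with smooth moduli. arXiv:2601.10927.

\bibitem{fp} A.~de Faveri and M.~Pandey. The sixth moment of the Riemann zeta function. arXiv:2610.01035.

\bibitem{fkm} \'E.~Fouvry, E.~Kowalski, and P.~Michel. Algebraic twists of modular forms and Hecke orbits. {\em Geom. Funct. Anal.}, 25:580--657, 2015.

\bibitem{fi} J.~Friedlander and H.~Iwaniec. A mean-value theorem for character sums. {\em Michigan Math. J.}, 39:153--159, 1992.

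\bibitem{gk} S.~W. Graham and G.~Kolesnik. {\em Van der Corput's method of exponential sums}. Cambridge University Press, 1991.

\bibitem{gr} S.~W. Graham and C.~J. Ringrose. Lower bounds for least quadratic nonresidues. In {\em Analytic number theory (Allerton Park, IL, 1989)}, pages 269--309. Birkh\"auser, 1990.

\bibitem{hb} D.~R. Heath-Brown. Hybrid bounds for Dirichlet $L$-functions. {\em Invent. Math.}, 47:149--170, 1978.

\bibitem{hb12} D.~R. Heath-Brown. The twelfth power moment of the Riemann zeta-function. {\em Quart. J. Math. Oxford (2)}, 29:443--462, 1978.

\bibitem{hormander} L.~H\"ormander. {\em The analysis of linear partial differential operators I}. Springer, second edition, 1990.

\bibitem{irving} A.~J. Irving. Estimates for character sums and Dirichlet $L$-functions to smooth moduli. With an appendix by \'E.~Fouvry, E.~Kowalski and P.~Michel. arXiv:1503.07156.

\bibitem{ik} H.~Iwaniec and E.~Kowalski. {\em Analytic number theory}. American Mathematical Society, 2004.

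\bibitem{katz} N.~M. Katz. {\em Exponential sums and differential equations}. Princeton University Press, 1990.

\bibitem{mil} D.~Mili\'cevi\'c. Sub-Weyl subconvexity for Dirichlet $L$-functions to prime power moduli. {\em Compos. Math.}, 152:825--875, 2016.

\bibitem{nunes} R.~M. Nunes. The twelfth moment of Dirichlet $L$-functions with smooth moduli. {\em Int. Math. Res. Not. IMRN}, 2021.

\bibitem{openai} OpenAI. The quasi-Riemann hypothesis: a zero-free half-plane $\Re s>7/8$. Preprint, 2026, github.com/openai/math.

\bibitem{py} I.~Petrow and M.~P. Young. The fourth moment of Dirichlet $L$-functions along a coset and the Weyl bound. {\em Duke Math. J.}, 172:1879--1960, 2023.

\bibitem{pintz} J.~Pintz. A consequence of the classical Lindel\"of hypothesis for the density of zeros of general Dirichlet series. arXiv:2611.34587.

\bibitem{wx} J.~Wu and P.~Xi. Arithmetic exponent pairs for algebraic trace functions and applications. With an appendix by W.~Sawin. {\em Algebra Number Theory}, 15:2123--2172, 2021.

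\end{thebibliography}
\end{document}
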